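\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amscd,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[prop]{Remark}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\D{{\mathcal D}}
\def\cL{{\mathcal L}}
\def\cS{{\mathcal S}}
\def\cF{{\mathcal F}}
\def\cE{{\mathcal E}}
\def\co{\colon\thinspace}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Or}{O}
\begin{document}
\title{Smoothing theory for families of open 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
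\begin{abstract}
We show that the smoothing theory of Kirby--Siebenmann and Morlet, with any number of parameters, holds on every connected open 4-manifold, provided that one uses smoothings in which each end contains every compact piece of every exotic $\R^4$. The space of these smoothings is weakly equivalent to the space of vector bundle structures on the tangent microbundle. Consequently, a topological bundle of open 4-manifolds can be smoothed fiberwise exactly when its vertical tangent microbundle admits a vector bundle structure. We also obtain an h-principle for embeddings, compute diffeotopy groups, and identify the compactly supported diffeomorphism group of the universal $\R^4$ with $\Omega^5(\Top(4)/\Or(4))$. The main tool is a smooth engulfing theorem.
\end{abstract}
\maketitle

\section{Introduction}\label{Intro}

In every dimension but four, the difference between smooth and topological manifolds is governed by homotopy theory. For a topological $n$-manifold $X$, let $\cL(X)$ be the space of vector bundle structures on its tangent microbundle. This is the space of sections of a bundle over $X$ with fiber $\Top(n)/\Or(n)$. When $n\ne4$, the space of smoothings of $X$ is weakly equivalent to $\cL(X)$ \cite[Essay~V]{KS}, \cite{BL}. This one statement classifies smoothings up to isotopy, decides which topological fiber bundles can be smoothed, and compares $\Diff(X)$ with $\Homeo(X)$ in all degrees. Its compactly supported version gives Morlet's equivalence $\Diff_c(\R^n)\simeq\Omega^{n+1}(\Top(n)/\Or(n))$.

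In dimension four the theory fails at once, since $\cL(\R^4)$ is connected while $\R^4$ has uncountably many smoothings. Gauge theory has also produced exotic diffeomorphisms and nonsmoothable bundles of compact 4-manifolds \cite{R}, \cite{KKN}, \cite{Ko}. For open manifolds, Gompf \cite{G2} found exotic smoothings $R$ of $\R^4$ whose diffeotopy group $\D(R)=\pi_0\Diff(R)$ is uncountable, where the theory would predict two elements. He observed that the universal $\R^4$ of Freedman and Taylor \cite{FT}, denoted $R_U$, behaves differently, and asked for a description of its diffeotopy group.

We prove that the whole theory is nevertheless valid on every open 4-manifold, for a natural class of smoothings. Call a connected, open, smooth 4-manifold {\em saturated} if every neighborhood of every end contains a smooth copy of every compact piece of every exotic $\R^4$ (Definition~\ref{sat}). Any smoothing can be made saturated by end sums with $R_U$, which do not change the topological manifold. The space of saturated smoothings of a topological manifold $X$ is
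$$\cS(X)=\coprod_{X'}\Homeo(X,X')/\Diff(X'),$$
where $X'$ ranges over the diffeomorphism types of saturated manifolds.

\begin{thm}\label{main} For every connected, open, topological 4-manifold $X$, the natural map $\cS(X)\to\cL(X)$ is a weak homotopy equivalence.
\end{thm}

\noindent There is no hypothesis on the fundamental group, the ends or the orientability of $X$. The first consequence does not mention saturation.

\begin{cor}\label{bundles} A topological fiber bundle over a CW complex, with fiber a connected open 4-manifold, admits the structure of a smooth fiber bundle if and only if its vertical tangent microbundle admits a vector bundle structure.
\end{cor}

\noindent Here a smooth fiber bundle is one whose structure group is the diffeomorphism group of some smoothing of the fiber. Thus, Quinn's theorem that open 4-manifolds are smoothable \cite{Q1} extends to families over any base, subject only to the obvious necessary condition.

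Since $\Top(4)/\Or(4)$ is known in low degrees, we can compute diffeotopy groups. We write $\D_+$ for the orientation-preserving subgroup.

\begin{thm}\label{groups} (a) For every saturated $X$ there is an exact sequence
$$\pi_1\Homeo(X)\to H^2(X;\Z_2)\to\D(X)\to\pi_0\Homeo(X)\to H^3(X;\Z_2),$$
in which the last arrow is a map of pointed sets.

\noindent(b) If $N$ is a closed, simply connected, smooth 4-manifold, then $\D_+(N\#R_U)$ is isomorphic to the automorphism group of the intersection form of $N$.

\noindent(c) $\Diff(R_U)$ is weakly equivalent to $\Or(4)$.
\end{thm}

\noindent The manifold in (b) is a smoothing of $N$ minus a point. Part (c) is the case $X=\R^4$ of Theorem~\ref{main}, and contains the answer to \cite[Problem~5.2]{G2}. With more work we reach compact supports, and find that Morlet's theorem holds in dimension four with $R_U$ in place of Euclidean space.

\begin{thm}\label{morlet} $\Diff_c(R_U)$ is weakly equivalent to $\Omega^5(\Top(4)/\Or(4))$.
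\end{thm}

\noindent Theorem~\ref{compact} gives the corresponding statement for $N\#R_U$, where $N$ is any closed 4-manifold.

All of these results come from an h-principle for codimension-0 embeddings into a saturated manifold (Theorem~\ref{hprin}), the analog of a high-dimensional theorem of Lashof \cite{La2}. This h-principle characterizes saturated manifolds (Remark~\ref{converse}). It also nearly eliminates exotic knotting.

\begin{cor}\label{surfaces} In a saturated manifold, each topological isotopy class of closed, connected, locally flat surfaces contains at least one and at most two smooth isotopy classes.
\end{cor}

The closest earlier work is that of Freedman and Taylor \cite{FT}, who used end sums to smooth Whitney disks and so to trivialize h-cobordisms. The unparametrized part of Theorem~\ref{main} should be regarded as going back to them, and our Lemma~\ref{disk} adapts their idea. Gompf used their method to show that every diffeomorphism of the end of $R_U$ extends over $R_U$ \cite[Theorem~5.1]{G2}. In another direction, immersion theory classifies smoothings of an open 4-manifold up to sliced concordance \cite{La1}, \cite{LT}. A sliced concordance is a submersion that need not be a bundle, and all smoothings of $\R^4$ are sliced concordant, so that theory does not produce diffeomorphisms. Other positive results change the topology by connected sums with $S^2\times S^2$ \cite{LS}, \cite[Section~8.6]{FQ}, \cite{GOP}, or concern surfaces with a geometric dual \cite{CK1}, \cite{CK2}.

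Our task is therefore to pass from submersions to bundles. In high dimensions, Kirby and Siebenmann do this by engulfing \cite[Essay~II]{KS}. In dimension four, smooth engulfing requires pulling two 2-complexes apart by an isotopy, which is impossible in general. We show that it is possible in a topological product $M^3\times\R$ that contains enough exotic pieces (Theorem~\ref{engulf}). The main observation is that the isotopy can be supported near a third 2-complex, the vertical wall over the set where the projections of the first two meet. A neighborhood of this wall can be smoothed one disk at a time.

Section~\ref{Review} collects the results that we quote. Section~\ref{Sat} introduces saturated smoothings, and Section~\ref{Engulf} proves the engulfing theorem. Section~\ref{Families} deduces the h-principle, which is applied to diffeomorphism groups in Section~\ref{Groups} and to compact supports in Section~\ref{Compact}. Noncompact manifolds have no boundary unless otherwise indicated, and no orientations are assumed. Embeddings need not be proper. A set is {\em bounded} if its closure is compact, and ``near $C$'' means on some neighborhood of $C$. As in \cite{G2}, an {\em $\R^4$-homeomorph} is a smooth manifold homeomorphic to $\R^4$, and $\natural$ denotes end sum. We often use the fact that a closed set of dimension at most 2 cannot separate a connected 4-manifold.

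\section{Review of smoothing theory}\label{Review}

A {\em family} of immersions, embeddings or homeomorphisms $Y\to X$ of 4-manifolds, parametrized by a compact polyhedron $D$, is a map $D\times Y\to D\times X$ over $D$ that is a local homeomorphism, open embedding or homeomorphism, respectively. It is {\em smooth} if its members are local diffeomorphisms whose derivatives of all orders depend continuously on the parameter. Families over simplices form Kan complexes $\Imm^t(Y,X)$, $\Emb^t(Y,X)$ and $\Homeo(Y,X)$, with smooth versions $\Imm^d(Y,X)$, $\Emb^d(Y,X)$ and $\Diff(Y,X)$. We refer to these as spaces. If the source is a compact manifold $K$, we give it an external collar and use germs along $D\times K$. A subscript $c$ indicates compact support.

We use the parametrized isotopy extension theorem, in its relative form, in both categories; see \cite{EK}, \cite{Si} for the topological case. For compact $K\subset L$, it makes the restrictions $\Emb^*(L,X)\to\Emb^*(K,X)$ into Kan fibrations for $*=t,d$. For $K\subset X$, it does the same for $\Homeo_c(X)\to\Emb^t(K,X)$ and $\Diff_c(X)\to\Emb^d(K,X)$.

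We model $\cL(X)$ by the complex of fiberwise smooth structures on the tangent microbundle, as in \cite[Essay~V]{KS}. These pull back under topological immersions, and restriction to germs along a compact submanifold is a Kan fibration. A smoothing of $X$ determines a base point of $\cL(X)$, and smooth families of immersions preserve base points. Homotopy fibers are taken over these base points.

\begin{thm}[Immersion theory \cite{Le}, \cite{La1}]\label{imm} Let $K\subset\inter L$ be compact smooth 4-manifolds without closed components, and let $X$ be a smooth 4-manifold.

\noindent(a) If every component of $L-K$ meets $\partial L$, so that $L$ is built from $K$ with handles of index at most 3, then $\Imm^t(L,X)\to\Imm^t(K,X)$ is a Kan fibration.

\noindent(b) $\Imm^d(K,X)\to\Imm^t(K,X)\to\cL(K)$ is a homotopy fiber sequence.
\end{thm}

\noindent Part (b) combines the smooth and topological immersion theorems, which identify the first two spaces with spaces of vector bundle maps and microbundle maps.

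\begin{thm}[Freedman and Quinn]\label{FQ} Let $Z$ be a topological 4-manifold.

\noindent(a) Suppose a smoothing is given near a closed set $C\subset Z$, making $C$ a smooth codimension-0 submanifold. If $Z-C$ has no bounded component, then some smoothing of $Z$ agrees with the given one near $C$. If $Z$ is connected and open, every component of $\cL(Z)$ is represented by a smoothing.

\noindent(b) A locally flat surface in $Z$ has a normal vector bundle, unique up to ambient isotopy. This also holds relative to a closed set near which a normal bundle is given.

\noindent(c) Let $\sigma$ and $\tau$ be smoothings of $Z$, and let $\Delta$ be a point or a $\tau$-smooth arc, with $\sigma=\tau$ near $\partial\Delta$. Then some homeomorphism $(Z,\tau)\to(Z,\sigma)$, compactly supported in a preassigned neighborhood of $\inter\Delta$, is a local diffeomorphism near $\Delta$.

\noindent(d) Suppose $Z$ is smooth and $\Delta$ is a locally flat 2-disk that is smooth near $\partial\Delta$. Then some homeomorphism, compactly supported in a preassigned neighborhood of $\inter\Delta$, sends $\Delta$ to a disk that is smooth except at one interior point.

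\noindent(e) The map $\Top(4)/\Or(4)\to\Top/\Or$ is 5-connected. Hence, $\pi_i(\Top(4)/\Or(4))$ is $\Z_2$ for $i=3$ and vanishes for all other $i\le4$.
\end{thm}

\noindent See \cite[Sections~8.2 and~8.7]{FQ} and \cite{La1} for (a), \cite[Section~9.3]{FQ} for (b), \cite[Section~8.1]{FQ} for (c), and \cite[Theorem~8.7A]{FQ} with \cite{GGHKP} for (e). Part (d) combines two theorems. Quinn's handle straightening \cite[Section~2.2]{Q1} isotopes the core of a topological 2-handle to the core of a smoothly embedded Casson handle inside it. By a theorem of Freedman \cite{F}, the latter core is isotopic, rel boundary and with compact support, to one that is smooth except at a point \cite[Theorem~2.7]{G3}. See also \cite[Section~6]{G1}.

A smooth 4-manifold $X$ without closed components has the homotopy type of a 3-complex, so (e) and obstruction theory give
\begin{equation}\label{low}
\pi_0\cL(X)\cong H^3(X;\Z_2),\qquad \pi_1\cL(X)\cong H^2(X;\Z_2).
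\end{equation}

\section{Saturated smoothings}\label{Sat}

\begin{de}\label{sat} A smooth 4-manifold is {\em rich} if every compact subset of every $\R^4$-homeomorph has a neighborhood that smoothly embeds in it. An open set $O\subset Z$ is {\em rich at infinity} if $O-E$ is rich for every compact $E\subset Z$. A connected open manifold $X$ is {\em saturated} if every unbounded component of the complement of every compact set is rich.
\end{de}

\noindent In a saturated manifold, these components are automatically rich at infinity. The embedded neighborhoods can be taken to be homeomorphic to $\R^4$. They can also be given either orientation, since the definition applies to $R\natural\overline R$. The universal $\R^4$ satisfies $R_U\natural R\approx R_U$ for every $\R^4$-homeomorph $R$ \cite{FT}. Taking $R$ to be an infinite end sum shows that $R_U$ is saturated.

\begin{prop}\label{exist} For every connected, open, topological 4-manifold $X$, each component of $\cL(X)$ is represented by a saturated smoothing.
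\end{prop}

\begin{proof}
Represent the component by a smoothing $\sigma$. Exhaust $X$ by compact submanifolds $L_n$ whose complements have no bounded components. For every $n$, choose a smooth proper ray in each component of $X-L_n$. These rays form a locally finite family, and we may assume they are disjoint. End summing with $R_U$ along each gives a saturated smoothing $\sigma'$ that equals $\sigma$ outside closed tubular neighborhoods of the rays. The identity of $X$ is isotopic through embeddings to an embedding $e$ that misses these neighborhoods. Since $e^*\sigma=e^*\sigma'$, the two smoothings lie in the same component of $\cL(X)$.
\end{proof}

Richness lets us extend Theorem~\ref{FQ}(c) to disks.

\begin{lem}[cf.\ \cite{FT}]\label{disk} Let $\sigma$ and $\tau$ be smoothings of $Z$ that agree near the boundary of a $\tau$-smooth 2-disk $\Delta$. Let $O$ be a connected open set with $O\cap\Delta=\inter\Delta$ that is rich at infinity for $\sigma$. Then some homeomorphism $(Z,\tau)\to(Z,\sigma)$, compactly supported in $O$, is a local diffeomorphism near $\Delta$.
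\end{lem}

\begin{proof}
It suffices to send $\Delta$ to a $\sigma$-smooth disk. Indeed, we can then adjust the homeomorphism so that it restricts to a diffeomorphism of the disks. By Theorem~\ref{FQ}(b), we can further make it a vector bundle map between their smooth normal bundles, and such a map can be homotoped to be smooth. These changes take place near a compact subset of the interior of the disk.

We now work in the smoothing $\sigma$. By Theorem~\ref{FQ}(d), we may assume $\Delta$ is smooth except at a point $p$. Choose a smooth 4-ball $N\subset O$ about $p$ with boundary transverse to $\Delta$, and set $\Sigma=\Delta\cap N$ and $\Delta^*=\Delta-\inter N$. Delete a point of $\partial N-\Delta$ from $N$, and identify the result diffeomorphically with $\R^3\times[0,\infty)$, with $p$ above level 4. By Theorem~\ref{FQ}(b), the standard smoothing near $\R^3\times(-\infty,3]$ extends over a tubular neighborhood of $\Sigma$ so that $\Sigma$ is smooth. What remains of $\R^3\times\R$ is connected and unbounded. Thus, Theorem~\ref{FQ}(a) gives a smoothing $R$ of $\R^3\times\R$, standard below level 3, in which $\Sigma$ is smooth.

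Choose a round 3-ball $B$ and $s>4$ with $\Sigma\subset\inter B\times[0,s)$. By richness, there is a smooth embedding $j$ of a neighborhood of $B\times[2,s]\subset R$ into $O-(\Delta\cup N)$. Removing $\Delta^*$ and the two disjoint flat balls $B\times[0,1]$ and $j(B\times[2,s])$ leaves $O$ connected. If $j$ has the appropriate orientation, we can therefore join the faces $B\times\{1\}$ and $j(B\times\{2\})$ by a smooth 1-handle $B\times[1,2]$ running through this complement. The three parts form a smooth embedding $i$ of $B\times[0,s]\subset R$ into $O$. It equals the inclusion on $B\times[0,1]$, and its image meets $\Delta^*$ only in $B\times\{0\}$. Hence, $\Delta^*\cup i(\Sigma)$ is a smooth disk.

Shrink $B\times[0,s]$ vertically into $B\times[0,1]$, fixing $B\times[0,\frac12]$. Precomposing with this shrink isotopes both $i$ and the inclusion into $N$ to the same topological embedding. The isotopies stay in $O$ and meet $\Delta^*$ only along the fixed base. Isotopy extension now sends $\Delta$ to $\Delta^*\cup i(\Sigma)$.
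\end{proof}

\begin{cor}\label{rect} Let $\sigma$ and $\tau$ be smoothings of a connected $Z$. Let $C\subset Z$ be a closed set of dimension at most 2, with $Z-C$ rich at infinity for $\sigma$. Let $J$ be a finite union of $\tau$-smoothly embedded rectangles, with $\sigma=\tau$ near $C\cap J$. Then some homeomorphism $(Z,\tau)\to(Z,\sigma)$, compactly supported in $Z-C$, is a local diffeomorphism near $J$.
\end{cor}

\begin{proof}
We compose finitely many homeomorphisms, replacing $\tau$ and $J$ by their images each time. Triangulate the first rectangle so finely that $\sigma=\tau$ near every simplex meeting $C$. Keeping these simplices fixed, apply Theorem~\ref{FQ}(c) to the remaining vertices and then to the remaining edges. Each remaining triangle contains a smooth disk $\Delta$ outside whose interior the smoothings already agree. Apply Lemma~\ref{disk}, taking $O$ to be the complement of $C$ and of the part of the rectangle outside $\inter\Delta$. When all triangles have been treated, add the rectangle to $C$ and pass to the next one.
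\end{proof}

\section{Engulfing}\label{Engulf}

In this section, $M$ is a closed, connected 3-manifold and $\sigma$ is a smoothing of $V=M\times\R$. Smoothness refers to $\sigma$ unless we specify another smoothing. In particular, translation in the $\R$-direction need not be smooth.

\begin{thm}\label{engulf} Let $U\subset M$ be an open set such that $U\times(s,\infty)$ is rich for every $s$, and let $F\subset M-\cl U$ be compact. Then for any $a,b\in\R$, some compactly supported smooth isotopy of $V$ moves $M\times(-\infty,b]$ off of $F\times[a,\infty)$.
\end{thm}

We first reduce both sets to 2-complexes, using dual skeleta in the manner of Stallings \cite{St}. Taylor uses a similar reduction in \cite{T}. This step needs no richness.

\begin{lem}\label{thin} Let $F\subset M$ be compact, with an open neighborhood $W$. There is a finite smooth 2-complex $P\subset W\times(-\infty,2)$ such that, for every neighborhood $N$ of $P$, some compactly supported smooth isotopy moves $A=F\times(-\infty,1]$ into $N\cup(W\times(-\infty,-3))$.
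\end{lem}

\begin{proof}
Choose an open $W'\supset F$ with closure in $W$. Take a smooth triangulation of $V$ whose simplices have diameter less than a small $\epsilon$ in a product metric. Let $\Gamma$ be the union of the edges of the dual 1-skeleton that meet $M\times[-4,2]$. Set $Z=W'\times(-5,\frac32)$. Then $\Gamma\cap A$ is a compact subset of $Z$, and sliding upward shows that the pair $(Z,Z-A)$ is 1-connected. Homotopy implies isotopy for arcs in a 4-manifold, so a smooth isotopy with compact support in $Z$ moves $\Gamma$ off of $A$, first the vertices and then the edges. Its inverse sends $A$ to a set $A_1\subset W'\times(-\infty,\frac32)$ that misses $\Gamma$.

The compact set $E=A_1\cap(M\times[-\frac72,\infty))$ misses the whole dual 1-skeleton. Let $P$ be the union of the simplices of dimension at most 2 that come within $5\epsilon$ of $E$. Projecting $E$ radially in each 4-simplex gives a compact subset $E'$ of the 3-skeleton that misses the barycenters of the 3-simplices. A smooth isotopy that is radial in the 3-simplices, and supported near their interiors, moves a neighborhood of $E'$ into $N$. Precede it by a radial isotopy in the 4-simplices that moves $E$ into this neighborhood. No point moves farther than $3\epsilon$. For small $\epsilon$, both $P$ and the image of $A_1-E$ therefore lie in the required sets.
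\end{proof}

\begin{proof}[Proof of Theorem~\ref{engulf}]
We may assume $a=-1$ and $b=1$. Set
$$A_-=M\times(-\infty,-3],\qquad A_+=(M-U)\times[3,\infty),\qquad Z=V-(A_-\cup A_+).$$
Apply Lemma~\ref{thin} to $M\times(-\infty,1]$, and upside down to $F\times[-1,\infty)$ with $W=M-\cl U$. We obtain finite smooth 2-complexes $P$ below level 2 and $Q$ above level $-2$. Our two sets can be moved into any neighborhoods of $A_-\cup P$ and $A_+\cup Q$, respectively. After a small isotopy of $P$ in $Z$, we may assume $P\cap Q$ is finite.

It suffices to find a smooth isotopy with compact support in $Z$ whose final map $\Phi$ satisfies $\Phi(P)\cap Q=\emptyset$. For then the closed sets $\Phi(A_-\cup P)$ and $A_+\cup Q$ have disjoint neighborhoods $N_-$ and $N_+$. If $\theta_-$ and $\theta_+$ move our two sets into $\Phi^{-1}(N_-)$ and $N_+$, then $\theta_+^{-1}\circ\Phi\circ\theta_-$ is as required. We construct $\Phi$ in three steps. Write $S=M\times[-2,2]$ and $V_0=M\times(-3,3)$.

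\smallskip
{\em Step 1. We may assume that $\sigma$ is the product smoothing near $(P\cup Q)\cap S$.} We are free to replace $\sigma$, $P$ and $Q$ by their images under a homeomorphism with compact support in $V_0$, provided that $P$ stays below level 2 and $Q$ stays above level $-2$. Let $\tau$ be obtained from the product smoothing of $V_0$ by end summing with $R_U$ in two short vertical tubes, one at each end of $V_0$. Since $P\cup Q$ is closed and 2-dimensional, we can choose the tubes with closures disjoint from $S\cup P\cup Q$.

Subdivide $P$ and $Q$ finely, with the points of $P\cap Q$ as vertices. Consider the subcomplex formed by the closed simplices that meet $M\times[-\frac52,\frac52]$. By Theorem~\ref{FQ}(c), a small homeomorphism arranges that $\sigma=\tau$ near its 1-skeleton. This keeps the other simplices away from $S$ and preserves the height conditions on $P$ and $Q$. Now treat the triangles of the subcomplex one at a time by Lemma~\ref{disk}, with the roles of $\sigma$ and $\tau$ reversed. For a large disk $\Delta$ in the interior of such a triangle, take $O$ to be the complement of $(P\cup Q)-\inter\Delta$ in
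$$M\times(-3,2)\ \text{ if }\Delta\subset P,\qquad M\times(-2,3)\ \text{ if }\Delta\subset Q.$$
This set is connected. It is rich at infinity in $(V_0,\tau)$, since it contains all but a bounded part of one tube. Each of these homeomorphisms fixes the rest of $P\cup Q$ and preserves the height conditions. Since $\tau$ is the product smoothing near $S$, Step 1 is complete.

\smallskip
{\em Step 2. Smoothing a wall.} Let $\pi\co V\to M$ be the projection. By Step 1, each of $P\cap S$ and $Q\cap S$ is covered by finitely many compact pieces of surfaces that are smooth in the product smoothing. Perturb $P$ and $Q$ by small smooth isotopies, supported in the part of $V_0$ where $\sigma$ is the product smoothing, to put the projections of these pieces in general position. Then $\pi$ immerses each piece except at finitely many points. The singular values from either complex miss the projected pieces of the other, and the projected pieces of $P$ are transverse to those of $Q$. By compactness,
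$$\pi(P\cap S)\cap\pi(Q\cap S)\subset G,$$
where $G$ is a finite union of smoothly embedded compact arcs in $M$.

The wall $J=G\times[-2,2]$ is a finite union of rectangles. The manifold $Z$ is connected, and $Z-(P\cup Q)$ is rich at infinity because it contains $U\times(s,\infty)$ for large $s$. By Corollary~\ref{rect}, there is a homeomorphism $h$, compactly supported in $Z-(P\cup Q)$, that is a local diffeomorphism from the product smoothing to $\sigma$ on an open neighborhood $N$ of $J$ in $Z$.

\smallskip
{\em Step 3. Sliding down the wall.} Choose a small $\delta>0$ such that $P$ lies below level $2-\delta$ and $Q$ lies above level $-2+\delta$. Let $\chi\co M\to[0,1]$ be a smooth function, equal to 1 on $G$, with $(\operatorname{supp}\chi)\times[-2,2]\subset N$. Let $\beta\co\R\to[0,1]$ be a smooth function supported in $(-2,2)$ and equal to 1 on $[-2+\delta,2-\delta]$. Let $\varphi_t$ be the flow of the vector field $-\chi(x)\beta(u)\,\partial/\partial u$ in the product smoothing, where $(x,u)\in M\times\R$.

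We claim that $\varphi_4(P)\cap Q=\emptyset$. An intersection point would lie in $S$. The flow preserves $S$ and each vertical line, so the point would lie over $G$. But over $G$, the flow has carried $P$ to levels at most $-2+\delta$, below $Q$.

The flow is compactly supported in $N$, so $h\circ\varphi_t\circ h^{-1}$ is a $\sigma$-smooth isotopy with compact support in $Z$. Since $h$ fixes $P\cup Q$, we can take $\Phi=h\circ\varphi_4\circ h^{-1}$.
\end{proof}

\section{Families of embeddings}\label{Families}

Call a compact subset of $X$, or an embedding with that image, {\em nonenclosing} if its complement has no bounded component. This condition is invariant under isotopy. From now on, for a compact smooth 4-manifold $K$, the symbols $\Emb^t(K,X)$ and $\Emb^d(K,X)$ denote the spaces of nonenclosing embeddings. The space $\cF(K,X)$ of {\em formal embeddings} is the homotopy fiber of $\Emb^t(K,X)\to\cL(K)$.

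\begin{thm}\label{hprin} If $X$ is saturated, then $\Emb^d(K,X)\to\cF(K,X)$ is a weak homotopy equivalence for every compact smooth 4-manifold $K$.
\end{thm}

To apply the engulfing theorem, we need collars that contain rich tubes. For a compact manifold $L$ with boundary $M$, write $L_s=L\cup(M\times[0,s])$ and $L_\infty=L\cup(M\times[0,\infty))$.

\begin{lem}\label{collar} Let $X$ be saturated, and let $L\subset X$ be a compact, nonenclosing, topological 4-manifold with bicollared boundary $M$. Choose an open ball $U_i$ in each component of $M$. Then the inclusion extends to a topological embedding $\iota\co L_\infty\to X$ such that $\iota(U_i\times(s,\infty))$ is rich for all $i$ and $s$.
\end{lem}

\begin{proof}
There are only countably many compact smooth 4-manifolds. List the pairs $(i,N)$ for which $N$ is such a manifold and embeds in an $\R^4$-homeomorph, with each pair occurring infinitely often. Suppose $\iota$ has been defined on $L_n$, with nonenclosing image and bicollared frontier, and let $(i,N)$ be the next pair. Extend $\iota$ over $L_{n+1}$ using part of the collar. The set $\iota(U_i\times(n,n+1))$ lies in a component $W$ of $X-\iota(L_n)$. Since $W$ is rich, it contains a smooth copy of $N$ inside an open set homeomorphic to $\R^4$. A homeomorphism with compact support in $W$ shrinks this copy and moves it into $\iota(U_i\times(n,n+1))$. Compose $\iota$ with the inverse of this homeomorphism, and continue.
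\end{proof}

\begin{proof}[Proof of Theorem~\ref{hprin}]
We may assume $K$ has no closed component, since otherwise both spaces are empty. By Theorem~\ref{imm}(b), we can replace $\cF(K,X)$ by the space of paths $\gamma_t$ in $\Imm^t(K,X)$ for which $\gamma_0$ is a nonenclosing embedding and $\gamma_1$ is smooth. Smooth embeddings correspond to constant paths. Let $\gamma_{b,t}$ be a family of such paths, parametrized by $b$ in a $k$-disk $D$, with the paths constant for $b\in\partial D$. We must deform it to a family of constant paths, keeping the paths over $\partial D$ constant in $t$.

\smallskip
{\em Step 1. Extending the immersions.} Identify $K$ with its image under one $\gamma_{b,0}$. By isotopy extension, $\gamma_{b,0}=h_b|K$ for a compactly supported family of homeomorphisms $h_b$ of $X$. By Theorem~\ref{FQ}(a), the smoothing of $K$ extends to an auxiliary smoothing of $X$. Choose a compact, nonenclosing submanifold $L$, smooth in the auxiliary smoothing, whose interior contains $K$ and the supports of all $h_b$. In each component of $M=\partial L$, choose three concentric open balls of increasing radius, and denote their unions by $U\subset B\subset B^+$. Let $\iota$ be given by Lemma~\ref{collar}, applied to the components of $U$.

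Every component of the complement of $K\sqcup(\cl B^+\times[0,2])$ in $L_3$ meets $\partial L_3$. By Theorem~\ref{imm}(a), there is a family of topological immersions $g_{b,t}\co L_3\to X$ that equals $\gamma_{b,t}$ near $K$, equals $\iota$ near $\cl B^+\times[0,2]$, and equals $h_b\circ\iota$ when $t=0$ or $b\in\partial D$. Restrict it to $\inter L_2$ and extend it by $\iota$ to the open manifold
$$Y=\inter L_2\cup(B^+\times[0,\infty)).$$
For $0<s<2$, let $Y_s=\inter L_s\cup(B\times[0,\infty))$. Pulling back the original smoothing of $X$ by $g_{b,t}$ gives a smoothing $\sigma_{b,t}$ of $Y$. On $B^+\times[0,\infty)$ this is independent of $(b,t)$, and each component of $U\times(s,\infty)$ is rich.

We will construct a family of topological embeddings $e_{b,t}\co K\to Y$ such that
\begin{equation}\label{goal}
e_{b,1}\text{ is the inclusion, and the family } g_{b,t}\circ e_{b,t}\text{ is smooth.}
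\end{equation}
This will prove the theorem. Indeed, for $r\in[0,1]$, consider the paths $t\mapsto g_{b,rt}\circ e_{b,r}$. They start at embeddings and end at smooth immersions. They equal $\gamma_{b,t}$ when $r=1$, and are constant when $r=0$ or $b\in\partial D$.

\smallskip
{\em Step 2. Fix $(b,t)$ and compact sets $E'\subset Y_{1/2}$ and $E\subset Y_1$. Then some $\sigma_{b,t}$-smooth isotopy, compactly supported in $Y_1-E'$, moves $E$ into $Y_{1/2}$.}

By compactness, there are continuous functions $f_0<f_1$ from $M$ to $(0,\infty]$ with the following properties. Outside $B$ we have $f_0<\frac12$ and $f_1\le1$, while $f_1=\infty$ on $\cl U$. The parts of $E'$ and $E$ in $M\times[0,\infty)$ lie strictly below the graphs of $f_0$ and $f_1$, respectively. The open region $V$ between the graphs lies in $Y_1-E'$, and $E-V\subset Y_{1/2}$. Reparametrize the vertical lines to identify $V$ with $M\times\R$. In the new coordinates, $E\cap V$ is bounded above, and $V-Y_{1/2}$ lies in $(M-B)\times[a,\infty)$ for some $a$. The components of $U\times(s,\infty)$ are still rich. Now apply Theorem~\ref{engulf} to each component of $V$.

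\smallskip
{\em Step 3. Fix $t$ and a compact set $E\subset Y_1$. Then there is a family of isotopies $\varphi_{b,u}$, $0\le u\le1$, compactly supported in $Y_1$, with $\varphi_{b,0}=\id$ and $\varphi_{b,1}(E)\subset Y_{1/2}$ for all $b$. It is smooth in the sense that $g_{b,t}\circ\varphi_{b,u}\circ e_b$ is a smooth family whenever $g_{b,t}\circ e_b$ is.}

We use the covering dimension argument of \cite[Essay~II]{KS}. First, an isotopy $\varphi_u$ given by Step 2 for one parameter $b_0$ extends to nearby parameters. On a bounded neighborhood of its support, local inverses of $g_{b,t}$ give a family of embeddings $\chi_b$, for $b$ near $b_0$, with $\chi_{b_0}$ the inclusion and $g_{b,t}\circ\chi_b=g_{b_0,t}$. The isotopies $\chi_b\circ\varphi_u\circ\chi_b^{-1}$, extended by the identity, are smooth in the stated sense. They satisfy the conclusion of Step 2 for all $b$ in a compact neighborhood of $b_0$.

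Set $E_0=E$ and $E'_0=\emptyset$. For $j=0,\dots,k$ in turn, apply this to the pair $(E'_j,E_j)$ at every point of $D$. Choose finitely many of the resulting compact neighborhoods whose interiors cover $D$. Let $E_{j+1}$ be the union of $E_j$ with the supports of all the chosen isotopies. Let $E'_{j+1}$ be the union of $E'_j$ with all their final images of $E_j$. These are compact subsets of $Y_1$ and $Y_{1/2}$, respectively.

Since $\dim D=k$, we can cover $D$ by open sets $W_0,\dots,W_k$, where each $W_j$ is a finite disjoint union of open sets, each lying in a member of the $j$th cover. This assigns an isotopy $\varphi^j_{b,u}$ to each $b\in W_j$. Choose continuous functions $\rho_j\co D\to[0,1]$ supported in $W_j$, with $\max_j\rho_j=1$, and set
$$\varphi_{b,u}=\varphi^k_{b,u\rho_k(b)}\circ\cdots\circ\varphi^0_{b,u\rho_0(b)},$$
where the $j$th factor is the identity for $b\notin W_j$. Given $b$, choose $j$ with $\rho_j(b)=1$. When $u=1$, the factors before the $j$th send $E$ into $E_j$, the $j$th sends $E_j$ into $E'_{j+1}\subset Y_{1/2}$, and the later factors fix $E'_{j+1}$.

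\smallskip
{\em Step 4. Constructing $e_{b,t}$.} The family $g$ is a local homeomorphism $D\times I\times Y\to D\times I\times X$. Lifting the paths $t'\mapsto(b,t',g_{b,t}(y))$, starting at $(b,t,y)$, defines points $\psi_{b,t,t'}(y)$ with
$$\psi_{b,t,t}(y)=y,\qquad g_{b,t'}\circ\psi_{b,t,t'}=g_{b,t}.$$
The lifts are constant for $y\in B\times[0,\infty)$, and the rest of $Y_1$ lies in the compact set $L_1\subset Y$. Hence, there is a $\delta=1/m$, with $m$ a positive integer, such that whenever $|t-t'|\le\delta$, the map $\psi_{b,t,t'}$ is defined on all of $Y_1$ and sends $Y_{1/2}$ into $Y_1$. By uniqueness of lifts, these maps are embeddings depending continuously on the parameters.

We work backward from $t=1$ in $m$ steps. Suppose $e_{b,t}$ has been defined for some positive multiple $t$ of $\delta$, with all images in a compact set $E\subset Y_1$. Take $\varphi_{b,u}$ from Step 3, and for $0\le u\le1$ set
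$$e_{b,t-u\delta}=\psi_{b,t,t-u\delta}\circ\varphi_{b,u}\circ e_{b,t}.$$
Then $g_{b,t-u\delta}\circ e_{b,t-u\delta}=g_{b,t}\circ\varphi_{b,u}\circ e_{b,t}$ is a smooth family. For $u=1$ the images again lie in $Y_1$, so the induction continues. This establishes \eqref{goal}.
\end{proof}

\begin{Remark}\label{converse} Conversely, a connected open $X$ satisfying the conclusion of the theorem is saturated. Let $L\subset X$ be a compact, nonenclosing smooth submanifold, let $W$ be a component of $X-L$, and let $N$ be a compact, nonenclosing submanifold of an $\R^4$-homeomorph $R$. Since $\cL(R)$ is connected, a topological embedding $R\to W$ gives a formal embedding of $L\sqcup N$. Deform this to a smooth embedding. Its restriction to $L$ is formally, hence smoothly, isotopic to the inclusion. Extending that isotopy places a smooth copy of $N$ in $W$.
\end{Remark}

\begin{proof}[Proof of Corollary~\ref{surfaces}]
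Let $K$ be a normal disk bundle of the surface, with a smooth disk bundle structure. Its inclusion is nonenclosing. By \eqref{low}, $\cL(K)$ is connected with fundamental group $\Z_2$. By Theorem~\ref{hprin}, either one or two components of $\Emb^d(K,X)$ map to the component of the inclusion in $\Emb^t(K,X)$. By Theorem~\ref{FQ}(b), every smooth surface in the given topological isotopy class is the image of the zero section under an embedding in one of these components.
\end{proof}

\section{Diffeomorphism groups}\label{Groups}

We now prove the following form of Theorem~\ref{main}.

\begin{thm}\label{fiber} For saturated manifolds $X$ and $X'$, the sequence
$$\Diff(X,X')\to\Homeo(X,X')\to\cL(X)$$
is a homotopy fiber sequence.
\end{thm}

Exhaust $X$ by compact, nonenclosing, smooth submanifolds $K_n$. The spaces $\Emb^d(K_n,X')$, $\Emb^t(K_n,X')$ and $\cL(K_n)$ form towers of Kan fibrations. Passing to limits in Theorem~\ref{hprin}, we obtain a homotopy fiber sequence
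\begin{equation}\label{open}
\Emb^d(X,X')\to\Emb^t(X,X')\to\cL(X),
\end{equation}
where we include only embeddings that are nonenclosing on every $K_n$. This condition holds for all embeddings topologically isotopic to homeomorphisms. It holds for all embeddings when $X$ is an $\R^4$-homeomorph, since each $X-K_n$ is then connected.

For $*=t,d$, let $\Emb^*_0(X,X')$ consist of the embeddings that are topologically isotopic to homeomorphisms. These are unions of components, so Theorem~\ref{fiber} follows from \eqref{open} and the next lemma, which is a back-and-forth argument with parameters.

\begin{lem}\label{onto} For saturated $X$ and $X'$, the inclusions $\Homeo(X,X')\subset\Emb^t_0(X,X')$ and $\Diff(X,X')\subset\Emb^d_0(X,X')$ are weak homotopy equivalences.
\end{lem}

\begin{proof}
First note that for $f\in\Emb^*_0(X,X')$ and compact $K$, composition with $f$ is a weak equivalence
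\begin{equation}\label{comp}
\Emb^*(K,X)\to\Emb^*(K,X').
\end{equation}
For $*=t$, it is homotopic to an isomorphism. For $*=d$, the topological version commutes with the maps to $\cL(K)$, so the claim follows from Theorem~\ref{hprin}. The rest of the proof is the same in both categories.

Let $f_b$ be a family in $\Emb^*_0(X,X')$ over a disk $D$, consisting of isomorphisms over $\partial D$. Let $K\subset X$ and $L\subset X'$ be compact. We claim that the family can be deformed, rel $\partial D$ and rel $K$, until every $f_b(X)$ contains $L$. We may enlarge $K$ and $L$ to nonenclosing submanifolds. After composing with a compactly supported family of automorphisms of $X'$, and enlarging $L$ to contain their supports, we may assume that $f_b$ is independent of $b$ near $K$. We then identify $K$ with its image, and assume this lies in $\inter L$.

Let $\cE$ and $\cE'$ be the fibers of the restrictions $\Emb^*(L,X)\to\Emb^*(K,X)$ and $\Emb^*(L,X')\to\Emb^*(K,X')$ over the inclusions of $K$. By \eqref{comp}, applied to both $K$ and $L$, each $f_b$ induces a weak equivalence $\cE\to\cE'$. Over $\partial D$, the inclusion of $L$ in $X'$ is the image of $f_b^{-1}|L$. Hence, $f_b^{-1}|L$ extends to a family $e_b\in\cE$ over $D$ such that $f_b\circ e_b$ is homotopic in $\cE'$, rel $\partial D$, to the inclusion. Extend this homotopy to ambient isotopies of $X'$, stationary near $K$ and over $\partial D$. Composing $f_b$ with these proves the claim.

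Now apply the claim repeatedly, with the sets $K$ exhausting $X$ and the sets $L$ exhausting $X'$. At each stage, choose $K$ to contain the preimages of the previous $L$ under all of the current maps $f_b$. The concatenated deformation is eventually stationary on each compact subset of $X$. It therefore converges to a deformation rel $\partial D$ ending at a family of surjective embeddings, that is, of isomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The projection $\coprod_{X'}\Homeo(X,X')\to\cS(X)$ is a surjective Kan fibration. Its fiber over a saturated smoothing $\sigma$ is $\coprod_{X'}\Diff((X,\sigma),X')$. By Theorem~\ref{fiber}, this maps by a weak equivalence to the homotopy fiber over $\sigma$ of the composite map to $\cL(X)$. Thus, the homotopy fiber of $\cS(X)\to\cL(X)$ over $\sigma$ is weakly contractible. By Proposition~\ref{exist}, every component of $\cL(X)$ contains such a $\sigma$.
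\end{proof}

\begin{proof}[Proof of Corollary~\ref{bundles}]
The condition is clearly necessary. Conversely, let $X$ be the fiber. A vector bundle structure on the vertical tangent microbundle gives a section of the associated bundle with fiber $\cL(X)$. The weak equivalence $\cS(X)\to\cL(X)$ is $\Homeo(X)$-equivariant, so the section lifts up to homotopy to the associated bundle with fiber $\cS(X)$. Over each component of the base, such a lift reduces the structure group to some $\Diff(X')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{groups}]
Part (a) is the exact sequence of Theorem~\ref{fiber}, combined with \eqref{low}. For (c), the map $\Homeo(\R^4)\to\cL(\R^4)$ is equivalent to the projection $\Top(4)\to\Top(4)/\Or(4)$, whose base is connected and whose fiber is $\Or(4)$.

For (b), regard $X=N\#R_U$ as a saturated smoothing of $N-\{p\}$. Then $\Homeo(X)$ is the stabilizer of $p$ in $\Homeo(N)$. Since $N$ is simply connected, the inclusion of this stabilizer is bijective on $\pi_0$ and surjective on $\pi_1$. The orientation-preserving part of $\pi_0\Homeo(N)$ is the automorphism group of the intersection form \cite{F}, \cite{P}, \cite{Q2}, \cite{GGHKP}. Since $H^3(X;\Z_2)=0$, it remains by (a) to show that
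$$\pi_1\Homeo(X)\to H^2(X;\Z_2)\cong H^2(N;\Z_2)$$
is onto. As $\cL(X)$ is connected, we may compute this map using the smoothing inherited from $N$. A loop determines a homeomorphism $H$ of $N\times I$ rel boundary. Its image is the Kirby--Siebenmann class, in $H^3(N\times I,N\times\partial I;\Z_2)\cong H^2(N;\Z_2)$, of the smoothing pulled back by $H$.

By 5-dimensional smoothing theory \cite{KS}, every class $\kappa$ in this group is realized by a smoothing of $N\times I$ rel boundary. This is a smooth h-cobordism inducing the identity on homology. Smooth h-cobordisms between closed, simply connected 4-manifolds are classified up to diffeomorphism rel boundary by the induced isometry \cite{Kr}, so ours is diffeomorphic rel boundary to the product. Thus, $\kappa$ is realized by a homeomorphism $H$ of $N\times I$ rel boundary. By the topological pseudoisotopy theorem \cite{P}, \cite{Q2}, \cite{GGHKP}, $H$ is isotopic to the identity rel $N\times\{0\}$. It is therefore isotopic rel boundary to a level-preserving homeomorphism, which is the required loop.
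\end{proof}

\section{Compact supports}\label{Compact}

For a smooth 4-manifold $X$, let $\cL_c(X)$ be the space of structures that agree with the given one outside a compact set. Let $\cF_c(X)$ be the homotopy fiber of $\Homeo_c(X)\to\cL_c(X)$. This is the loop space of the homotopy quotient of $\cL_c(X)$ by $\Homeo_c(X)$, and the natural map
$$\alpha_X\co\Diff_c(X)\to\cF_c(X)$$
is a map of loop spaces. Let $\Phi(X)$ be the homotopy fiber of $\alpha_X$. A smooth open embedding induces maps of all these spaces, by extending by the identity, and isotopic embeddings induce homotopic maps.

\begin{thm}\label{compact} If $N$ is a closed, connected, smooth 4-manifold and $X=N\#R_U$, then $\alpha_X$ is a weak homotopy equivalence.
\end{thm}

\noindent Theorem~\ref{morlet} is the case $N=S^4$, since $\Homeo_c(\R^4)$ is contractible by the Alexander trick and $\cL_c(R_U)\simeq\Omega^4(\Top(4)/\Or(4))$.

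\begin{proof}
For any saturated $Y$ and compact, nonenclosing, smooth $K\subset Y$, restriction gives a map of homotopy fiber sequences
\begin{equation}\label{cut}
\begin{CD}
\Diff_c(Y-K)@>>>\Diff_c(Y)@>>>\Emb^d(K,Y)\\
@VVV @VVV @VV{\simeq}V\\
\cF_c(Y-K)@>>>\cF_c(Y)@>>>\cF(K,Y).
\end{CD}
\end{equation}
The right arrow is a weak equivalence by Theorem~\ref{hprin}. Hence, the left square is homotopy cartesian, and $\Phi(Y-K)\to\Phi(Y)$ is a weak equivalence.

We first treat $R_U$. Take $Y$ to be the oriented sum $R_U\#R_U$, and $K$ to be its neck $S^3\times I$. Then $Y-K=Y_-\sqcup Y_+$, where each $Y_\pm$ is a copy of $R_U-B^4$. Let $j\co Y_-\to R_U$ be the inclusion. Pushing inward along a ray running from $B^4$ to infinity gives orientation-preserving embeddings $i_\pm\co R_U\to Y_\pm$, with $j\circ i_-$ isotopic to the identity. The maps $i_-$ and $i_+$ are isotopic as embeddings in $Y$. Indeed, \eqref{open} identifies $\Emb^d(R_U,Y)$ with the homotopy fiber of $\Emb^t(\R^4,Y)\to\Top(4)/\Or(4)$, which is the frame bundle of $Y$.

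Let $x\in\pi_n\Phi(R_U)$. The elements $(i_-x,1)$ and $(1,i_+x)$ of $\pi_n\Phi(Y_-)\times\pi_n\Phi(Y_+)$ have the same image in $\pi_n\Phi(Y)$, so they are equal. Hence, $i_-x=1$, and applying $j$ gives $x=1$. Thus, $\Phi(R_U)$ is weakly contractible, and it remains to show that $\alpha_{R_U}$ is onto on $\pi_0$. For $x\in\pi_0\cF_c(R_U)$, the element $(i_-x,(i_+x)^{-1})$ of $\pi_0\cF_c(Y-K)$ becomes trivial in $\pi_0\cF_c(Y)$. It therefore comes from $\pi_1\cF(K,Y)\cong\pi_1\Emb^d(K,Y)$, so it lies in the image of $\pi_0\Diff_c(Y-K)$. Applying $j$ to the first coordinate shows that $x$ lies in the image of $\pi_0\Diff_c(R_U)$. This proves the theorem for $R_U$. By \eqref{cut} for $B^4\subset R_U$, the map $\alpha$ is also a weak equivalence for $R_U-B^4$.

Now let $X=N\#R_U$ and $K=N-\inter B^4$, so that $X-K=R_U-B^4$. By \eqref{cut}, $\Phi(X)$ is weakly contractible, and again only surjectivity on $\pi_0$ remains. Given $x\in\pi_0\cF_c(X)$, represent its image in $\pi_0\cF(K,X)$ by a smooth embedding $e$. It suffices to extend $e$ to some $f\in\Diff_c(X)$. For then $x$ and $f$ differ by an element coming from $\pi_0\cF_c(X-K)\cong\pi_0\Diff_c(X-K)$.

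By isotopy extension, $e$ extends to a compactly supported homeomorphism of $X$. Cut out $K$ and $e(K)$, and cap off with 4-balls. We obtain a homeomorphism $h\co R_U\to R'$ to another saturated $\R^4$-homeomorph, which is a local diffeomorphism near $B^4$ and outside a compact set. By Theorem~\ref{main}, $R'$ is diffeomorphic to $R_U$. Since every diffeomorphism of the end of $R_U$ extends over $R_U$ \cite[Theorem~5.1]{G2}, some diffeomorphism $R_U\to R'$ agrees with $h$ outside a compact set. By the disk theorem, we can arrange it to agree with $h$ near $B^4$ as well. Removing the balls and gluing in $e$ gives the required $f$.
\end{proof}

\end{document}
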